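# Rationality of ℓ-adic height pairings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Beilinson's ℓ-adic height pairing of homologically trivial cycles over a local or global field of odd characteristic takes rational values that do not depend on ℓ. Over a $p$-adic field with $p$ odd, the same assertion follows from the weight-monodromy conjecture. We also prove that conjecture, for odd $p$, for varieties whose special fiber has only ordinary double points.

## §1. Introduction: the results and an outline of the argument

**1.1.** *The local index.* Let $K$ be a local field with finite residue field of characteristic $p$, and $X$ a smooth projective $K$-variety of dimension $n$. Let $A$, $B$ be cycles on $X$ of codimensions $i$ and $n+1-i$ with disjoint supports. Fix a prime $\ell\ne p$, and assume that both cycles vanish in $H^*(X_{\bar K},\mathbb Q_\ell)$.

The weight-monodromy conjecture says that the powers $N^j:\mathrm{gr}^W_{a+j}H^a\to \mathrm{gr}^W_{a-j}H^a$ of the monodromy operator are bijective. It is a theorem if $\operatorname{char}K=p$ ([D], [It]). When it holds for $X$, the classes of $A$ and $B$ already vanish over $K^{nr}$, for weight reasons. Beilinson [B1, 2.1] then defines a linking number $\langle A,B\rangle_\ell\in\mathbb Q_\ell$.

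On a regular projective model $\mathcal X$ over the integers of $K^{nr}$, with special fiber $Y$, it is computed as follows. The class of the closure $\bar A$ is the image of some $\phi\in H^{2i}_Y(\mathcal X,\mathbb Q_\ell(i))$, and
$$\langle A,B\rangle_\ell=\bar A\cdot\bar B-\phi\cdot\bar B.\tag{1.1.1}$$
A finite extension of $K$ or an alteration of $X$ multiplies the index by a positive rational number independent of $\ell$. Over a global function field, the sum of the local indices, weighted by the degrees of the places, is the height pairing of [B1].

**1.2.** *The rationality conjecture.* Beilinson conjectured in [B1, 2.2] that $\langle A,B\rangle_\ell$ is a rational number independent of $\ell$. Without this one cannot add the finite and archimedean contributions over a number field; see [LL].

The conjecture is clear when $\phi$ can be chosen algebraic. This covers good reduction and algebraically trivial cycles ([B1], [Bl]), and totally degenerate abelian varieties [Ku]. It also holds if the strata of a semistable special fiber satisfy the standard conjectures ([BGS], [Z]). For function fields of higher dimension there is an ℓ-adic pairing [RS], and a rational one defined on a subgroup of cycles [Ka].

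**1.3.** *The results.* Consider the following condition.

(∗) *After a finite extension of $K$, $X$ has an alteration with a projective strictly semistable model $\mathcal X$ with the following property. For one prime $\ell\neq p$, the weight-monodromy conjecture holds for the generic fibers of $\mathcal X$ and of a complete flag of its hyperplane sections, chosen transversal to the strata of the special fiber.*

By de Jong's theorem, (∗) always holds if $\operatorname{char}K=p$.

**Theorem A.** *Suppose that $p$ is odd and (∗) holds. Then $\langle A,B\rangle_\ell$ is rational, and it is the same for all $\ell\neq p$ for which $A$ and $B$ are homologically trivial. In particular, Beilinson's conjecture is true over every local or global field of odd characteristic.*

**Theorem B.** *Let $K$ be a $p$-adic field with $p$ odd. If $X$ has a projective flat model whose special fiber has only ordinary double points, then $X$ satisfies the weight-monodromy conjecture for every $\ell\ne p$.*

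Theorem B is classical when there is one double point. Unlike Scholze's theorem on complete intersections [Sch], it assumes nothing about the global geometry of $X$.

*Warning.* The case $p=2$ is not treated. For $p$-adic $K$, Theorem A depends on (∗). We construct no algebraic cycles, and we do not show that homological triviality in characteristic $p$ is independent of $\ell$.

**1.4.** *Outline.* The class $\phi$ is obtained from $\bar A$ by a Green operator on the special fiber. This operator is composed of algebraic correspondences and inverse Lefschetz operators (§5). So the collection of indices lies in the ring $R\subset\prod_{\ell\ne p}\mathbb Q_\ell$ of degrees of motivated classes, in the sense of André [A]. We prove that $R=\mathbb Q$ in three steps.

In §2 we derive from the hard Lefschetz theorem that $R$ has real points, and that the Hodge–Riemann inequality holds at them. Moreover, an element positive at all these points is a product of ratios of Lefschetz determinants.

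In §3 we show that such a ratio is a rational number times a square *in $R$*. Frobenius orients the vanishing cohomology of a suitable hyperplane section, and we transport this orientation to the nearby cycles of a reducible section.

In §4 we iterate the extraction of square roots. This produces points of an anisotropic torus that are infinitely 2-divisible modulo rational points, and rationality follows.

Several ingredients have antecedents. Projective bundles are used as in [BG]. The relation between Frobenius and discriminants appears in [EJ], and Hilbert reciprocity was applied to intersection forms in [An]. The argument of §4 is a descent obstruction in the spirit of [St]. The Laplacian of §5 comes from [GN], and its use for weight-monodromy under the standard conjectures from [Sa].

## §2. Motivated classes and positivity

**2.1.** In §§2–4 varieties are over $k=\bar{\mathbb F}_p$, and are smooth and projective unless stated otherwise. We trivialize Tate twists. Set $H(X):=\prod_{\ell\ne p}H^*(X,\mathbb Q_\ell)$, a free graded module over $\prod_{\ell\neq p}\mathbb Q_\ell$. Algebraic and ample classes have rational coefficients. The Künneth projectors are algebraic [KM].

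By [D], an ample class $L$ belongs to an $\mathfrak{sl}_2$-triple with $[\Lambda,L]=\dim X-a$ on $H^a(X)$. Put
$$w:=e^{-\Lambda}e^Le^{-\Lambda},\qquad (x,y):=(-1)^{\lfloor a/2\rfloor}\textstyle\int x\cdot wy\quad\text{for }x,y\in H^a(X).$$
This form is nondegenerate, $w$-invariant, and multiplicative on exterior products. Let $f^\dagger$ denote the adjoint of $f$. For a correspondence $f$ of even degree one has $(f,f)=\operatorname{tr}(f^\dagger f)$, where the trace is the ordinary one.

**2.2.** *Motivated classes.* Let $a\le\dim X$ and $V=H^a(X)$. The form $\lambda\in V^*\otimes V^*$ defined by $L^{\dim X-a}$ is algebraic. So is its determinant $\det\lambda\in(\det V^*)^{\otimes2}$, viewed as a class on a power of $X$.

Call a class $v$ *motivated* if $v\otimes\delta$ is algebraic for some exterior product $\delta$ of such determinants. Motivated correspondences are closed under sums, tensor products, transposition and composition. Let $R$ be the ring of motivated classes on a point.

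**Lemma.** (i) *$\Lambda$ and $w$ are motivated.*

(ii) *$(\delta,\delta)\in\mathbb Q^\times$, and $R$ is spanned over $\mathbb Q$ by the numbers $(y,y)$ with $y$ algebraic.*

(iii) *Each element of $R$ is integral at almost all $\ell$.*

*Proof.* (i) Let $b$ be the rank of $V$. By Cramer's rule, $\lambda^{-1}\otimes\det\lambda$ is the image of $\bigwedge^{b-1}\lambda$ under the isomorphisms $\bigwedge^{b-1}V^*\to V\otimes\det V^*$. These are given by exterior multiplication with a Künneth projector, so $\lambda^{-1}$ is motivated. The operators $\Lambda$ and $w$ are polynomials in $L$, the Künneth projectors and the various $\lambda^{-1}$.

(ii) On $V^*$, the form $(\,,)$ differs from $\lambda^{-1}$ by nonzero rational factors on the Lefschetz components. This gives the first claim. For $x\in R$ with $x\delta$ algebraic, we have $x=(x\delta,\delta)/(\delta,\delta)$.

(iii) We follow Gabber [G]. It suffices to prove hard Lefschetz for $\mathbb Z_\ell$-cohomology modulo torsion, for almost all $\ell$. By weak Lefschetz we may assume that $\dim X=a+1$.

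For a smooth hyperplane section $X_t$, the lattice of $V$ is saturated in the unimodular lattice of $H^a(X_t)$. Hence it has the same discriminant group as its orthogonal complement. Suppose this group is nonzero. Then there is a Frobenius eigenvalue $\alpha$ on $V$ such that, for every $t$, $\alpha^{\deg t}$ is a root of the Frobenius polynomial of the complement modulo a prime above $\ell$. By [D, 4.5.1], for each $\alpha$ one of these polynomial values is nonzero. Only finitely many $\ell$ can occur. □

**2.3.** *Lefschetz quotients.* Let $\mathcal F$ be a $\mathbb Q$-local system with finite monodromy on a connected variety $Y$. Call it *admissible* if its class is an integral combination $\sum n_j[\pi_{j*}\mathbb Q]$ for finite étale maps $\pi_j:Y_j\to Y$.

Let $V=H^m(Y,\mathcal F)$ be the lowest nonzero cohomology, and suppose that $r:=\dim Y-m\ge1$. The highest cohomology is then in degree $m+2r$. Any product of $r$ ample classes maps $V$ isomorphically onto it: cut $Y$ by $r-1$ of them and apply weak and hard Lefschetz.

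A *Lefschetz quotient* is an operator
$$U=(cb)^{-1}(ca)\in\operatorname{End}V,$$
where $\mathcal F$ is admissible, $a,b$ are ample, and $c$ is a product of $r-1$ ample classes. By cutting, we may always assume that $r=1$.

We will use the following construction. Choose a connected variety $G$ with a free action of $S_N$ [Se] and an invariant ample class $h_G$. For a rational representation $\sigma$ of $S_N$, the local system $\mathcal F^{\boxtimes N}\otimes\sigma$ descends to $(Y^N\times G)/S_N$. Its lowest cohomology is the lowest part of the Schur functor $S_\sigma$ of the super module $H(Y,\mathcal F)$.

The descended system is admissible. Indeed, representations of symmetric groups are virtual permutation representations, and
$$[\mathcal A-\mathcal B]^{\boxtimes N}=\sum_j(-1)^j\operatorname{Ind}_{S_{N-j}\times S_j}^{S_N}\big[\mathcal A^{\boxtimes N-j}\boxtimes(\mathcal B^{\boxtimes j}\otimes\mathrm{sgn})\big].$$
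For a class or an operator $x$ on $Y$, write $x_N$ for the sum of its copies on the factors of $Y^N$.

**Lemma.** *If $U_1,U_2$ are Lefschetz quotients, then so are $U_1\otimes1+1\otimes U_2$ and $U_1\otimes U_2$.*

*Proof.* Write $U_j=b_j^{-1}a_j$ with $r=1$. On the lowest cohomology of $Y_1\times Y_2$, a product $(x_1+x_2)(y_1+y_2)$ of divisor classes acts as $x_1\otimes y_2+y_1\otimes x_2$.

For the sum, take $c=b=b_1+b_2$ and $a=2(a_1+a_2)$. For the product, take
$$c=a_1+b_2,\qquad a=\epsilon a_1+(a_2-\epsilon b_2),\qquad b=(b_1-\epsilon a_1)+\epsilon b_2$$
with $\epsilon>0$ small. Then $ca=a_1\otimes a_2$ and $cb=b_1\otimes b_2$. □

**2.4.** Let $P$ be the set of Lefschetz quotients of rank one. In rank one the degree $m$ is even, since $V$ carries a nondegenerate $(-1)^m$-symmetric form. When $r=1$ the quotient equals
$$\prod_j\det\big(b^{-1}a\mid H^m(Y_j)\big)^{n_j}.\tag{2.4.1}$$
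Thus $P\subset R^\times$.

The set $P$ contains $\mathbb Q_{>0}$ and is closed under sums, products and inverses. If $y\in P$, then $M-y\in P$ for large $M$, because $Mb-a$ is ample. So $P\cup\{0\}$ is an archimedean semiring in the ring $R_0:=P-P$, and it does not contain $-1$.

Let $\Phi$ be the set of homomorphisms $\varphi:R_0\to\mathbb R$ that are positive on $P$. Krivine's representation theorem ([M, 5.4.4]) says that $\Phi$ is nonempty and compact, and that
$$x\in R_0,\quad \varphi(x)>0\text{ for all }\varphi\in\Phi\quad\Longrightarrow\quad x\in P.\tag{2.4.2}$$

Call an operator *real* if its characteristic polynomial has coefficients in $R_0$, and its image under every $\varphi\in\Phi$ has only real roots.

**Lemma.** *Lefschetz quotients are real.*

*Proof.* Let $U=b^{-1}a$ have rank $N$. Apply the construction of 2.3 with $\sigma$ the sign or the trivial character, chosen so that the lowest cohomology is $\det V$. Put $a'=a_N+h_G$, $b'=b_N+h_G$ and $M=N+\dim G$. On $\det V$ we have
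$$\det(1-s+sU)=\big((1-s)b'+sa'\big)^M/\,b'^M.$$
Each ratio $a'^jb'^{M-j}/b'^M$ is a product of elements of $P$. So the polynomial has coefficients in $R_0$, and its image under $\varphi$ is positive for all real $s\in[0,1]$.

Fix $\varphi$, and let $\Sigma\subset\mathbb C$ be the set of characteristic roots of all Lefschetz quotients at $\varphi$. We have just seen that $\Sigma$ avoids $(-\infty,0]$. It is closed under conjugation, and under sums and products by 2.3. If $\theta\in\Sigma$ were not real, some $\theta^j+\bar\theta^j$ would be $\le0$, which is impossible. □

**2.5. Lemma.** *In the setting of 2.3, let $h$ be ample and $z$ algebraic of codimension $r$. Then $h^{-r}z\in\operatorname{End}V$ is real.*

*Proof.* A positive multiple $\nu z$ is the Chern character of a virtual bundle. Every vector bundle is a quotient of a sum of line bundles whose classes are proportional to $h$. Hence there are vector bundles $E_\pm$ of the same rank $e\geq2$ with $\operatorname{ch}E_\pm=f(h)\pm\nu z$, for one polynomial $f$.

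Twist both by the same multiple of $h$, so that the tautological classes $\xi_\pm$ on $\mathbb P(E_\pm)$ are ample. The direct image of $\xi_\pm^{e-1+j}$ is $\beta_jh^j$ for $j<r$. For $j=r$ it is $\beta_rh^r\pm\kappa z$ with $\kappa\neq0$.

The lowest cohomology of $\mathcal F$ on $\mathbb P(E_+)\times_Y\mathbb P(E_-)$ is still $V$. Put $b=\xi_++\xi_-$, $a=b+\xi_+$ and $M=r+2e-2$. The direct image of $b^M$ is a rational multiple of $h^r$. That of $b^{M-1}a$ is a rational multiple of $h^r$ plus
$$\Big(\tbinom{M-1}{e-1}-\tbinom{M-1}{e-2}\Big)\kappa z.$$
The coefficient of $z$ is nonzero. So $h^{-r}z$ is a rational affine function of a Lefschetz quotient. □

**2.6.** Let $X$ be connected of dimension $d\geq1$, with an ample class $L$. For an algebraic class $\gamma$, not necessarily homogeneous, let $u_\gamma$ be the degree 0 component of the operator $e^\Lambda\gamma e^{-\Lambda}$.

**Lemma.** *$u_\gamma$ is real on each $H^a(X)$.*

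*Proof.* We use induction on $a$. On $H^0$ the operator is a rational scalar.

Let $a>0$, and write $b_j$ for the Betti numbers. Build a Young diagram $\sigma$ starting from one box. For $j=a-1,\dots,0$ in turn, add $b_j$ rows of length $n_j$ on top if $j$ is even, and $b_j$ columns of height $n_j$ on the left if $j$ is odd. Take each $n_j$ large enough for the result to be a diagram, and let $N=|\sigma|$. The lowest part of $S_\sigma H(X)$ is
$$V=\bigotimes_{j<a}(\det H^j)^{\otimes n_j}\otimes H^a .$$
To see this, decompose $S_\sigma H(X)$ over chains of subdiagrams $\mu_0\subset\mu_1\subset\cdots$. The term of a chain has degree $\sum_j(N-|\mu_j|)$. If it is nonzero, each $\mu_j$ lies in the hook determined by the even and odd ranks of $H^{\le j}$. So the degree is minimal exactly when every $\mu_j$ is the whole intersection of $\sigma$ with that hook.

Let $m$ be the degree of $V$, and put $r=Nd-m$. For large $n_0$ we have $r\ge d$. If $\gamma$ has codimension $c$, then on $V$
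$$L_N^{r-c}\gamma_N=\kappa_c\,L_N^r\,(u_\gamma)_N,\qquad \kappa_c\in\mathbb Q_{>0}.$$
Indeed, $(u_\gamma)_N=\Lambda_N^c\gamma_N/c!$ on $V$, and both sides see only the Lefschetz component of $\gamma_Nv$ that lies in $L_N^cV$.

Thus for any $\gamma$ the operator $(u_\gamma)_N$ on $V$ has the form $L_N^{-r}z$, with $z$ algebraic and invariant. Apply 2.5 on $(X^N\times G)/S_N$, with $h=L_N+h_G$ and the class $z\,h_G^{\dim G}$. We find that
$$\sum_{j<a}n_j\operatorname{tr}(u_\gamma|H^j)+u_\gamma|H^a$$
is real. The scalar term lies in $R_0$ by induction. □

**2.7. Proposition.** (i) *$R=R_0$, and $\varphi((v,v))\ge0$ for every motivated $v$ and every $\varphi\in\Phi$.*

(ii) *If $c\in\mathbb Q_{>0}$ and the $f_j$ are motivated, then $S=c+\sum f_j^\dagger f_j$ has a motivated inverse.*

*Proof.* (i) By 2.2(ii) and the identity $(v,v)(\delta,\delta)=(v\otimes\delta,v\otimes\delta)$, it is enough to treat an algebraic class $y\in H^{2d-2j}(X)$. We must show that $(y,y)$ lies in $R_0$ and is nonnegative at $\varphi$.

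Write $\tilde x=e^{-\Lambda}x$. Since $we^\Lambda=e^{-\Lambda}e^L$, for $x,x'\in H^{2j}$ we have
$$(x,u_\gamma x')=(-1)^j\textstyle\int\tilde x\,e^L\gamma\,\tilde x'.$$
If $\gamma$ is the class of a point, this shows that $u_\gamma$ is a nonzero rational multiple of the orthogonal projector $e$ onto $L^j$.

The class $e^L\widetilde{L^j}$ is a polynomial in $L$ with nonzero constant term. For $\gamma=y\,(e^L\widetilde{L^j})^{-1}$ and $u=u_\gamma$, the formula gives $uL^j=w^{-1}y$. Hence
$$(y,y)=(L^j,L^j)\operatorname{tr}(u^2e),\qquad (L^j,L^j)\in\mathbb Q_{>0}.$$

By 2.6, $u+te$ is real for all rational $t$. Since $e$ has rank one,
$$\det(s-u-te)=\det(s-u)\,(1-t\,g(s)),\qquad g(s)=\sum_{l\geq0}\operatorname{tr}(u^le)s^{-l-1}.$$
So the coefficients of $g$ lie in $R_0$. After applying $\varphi$, the left side has real roots for all real $t$, by continuity. Thus $\varphi(g)$ takes no nonzero real value on the upper half-plane. As $\varphi(g)\sim1/s$, it maps that half-plane into the lower one.

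It follows that $\varphi(g)=\sum c_l/(s-\theta_l)$ with $\theta_l$ real and $c_l>0$. Therefore $\varphi(\operatorname{tr}u^2e)=\sum c_l\theta_l^2\ge0$.

(ii) Let $\theta$ run over the characteristic roots of $S$ at $\varphi$. Apply (i) to the maps $f_j\,q(S)$. This gives $\sum(\theta-c)q(\theta)^2\ge0$ for all rational polynomials $q$, hence for all real ones. So every $\theta$ is real and $\ge c$. By (2.4.2), $\det S\in P\subset R^\times$. Now use the Cayley–Hamilton theorem. □

## §3. Nearby cycles and square roots

**3.1.** From now on $p$ is odd. By a *motive* we mean a free summand of some $H(X)$ cut out by a motivated projector; its grading is ignored. A *quadratic motive* is a motive with a motivated symmetric form whose inverse is also motivated. An *orientation* of it is a motivated generator $\omega$ of its determinant whose square lies in $\mathbb Q^\times$.

Orientability is unchanged when the form is scaled by a rational number. If two of $M$, $M'$, $M\oplus M'$ are orientable, so is the third. If $M$ has a motivated skew endomorphism with determinant in $\mathbb Q^\times$, then its Pfaffian is an orientation. In particular, $M\oplus M$ and all hyperbolic motives are orientable.

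**Proposition.** *Let $Z$ have dimension $m+1$ with $m$ even, and let $L$ be ample. Then $V=H^m(Z)$, with the form $\int Lxy$, is orientable.*

**Corollary.** *Every element of $P$ has the form $qx^2$ with $q\in\mathbb Q_{>0}$ and $x\in R^\times$.*

*Proof of the corollary.* Orientations of $V$ for two ample classes $a$ and $b$ differ by a unit of $R$. So $\det(b^{-1}a)\in\mathbb Q^\times R^{\times2}$. Now use (2.4.1), and apply some $\varphi\in\Phi$ to find the sign of $q$. □

The proposition is proved in 3.3–3.5. We first need an analogue of the Akizuki–Nakano vanishing theorem.

**3.2.** Let $\mathcal Y$ have dimension $n$, and let $D_I\cup D_J$ be a strict normal crossings divisor with components indexed by $I\sqcup J$. For $S\subset I\sqcup J$ let $D^S$ be the intersection of the corresponding components. Put $E=\bigoplus_SH(D^S)$, with $H^q(D^S)$ in degree $q+|S|$.

Let $\rho_i$ and $\gamma_i$ be the restriction and Gysin maps, with Koszul signs. Then $E$, with the differential $d=\sum_I\rho_i+\sum_J\gamma_j$, computes $\mathrm{gr}^WH^*(\mathcal Y\smallsetminus D_J,D_I)$.

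**Lemma.** *Suppose that $L=\sum_Ia_iD_i-\sum_Jb_jD_j$ is ample, with all $a_i,b_j>0$. Then there is a motivated map $\kappa:E^n\to E^{n-1}$ such that $\kappa dx-x$ is a coboundary for every $x\in E^{n-1}$.*

*Proof.* The only nonzero anticommutators among the maps $\rho$ and $\gamma$ are $\{\rho_i,\gamma_i\}=D_i$. So $d'=\sum_Ia_i\gamma_i-\sum_Jb_j\rho_j$ satisfies $\{d,d'\}=L$.

Each of these maps $f$ commutes with $L$ and has $\mathfrak{sl}_2$-weight one, so $w^{-1}fw=[\Lambda,f]$. The projection formula then gives
$$[\Lambda,\gamma_i]=\rho_i^\dagger,\qquad [\Lambda,\rho_i]=-\gamma_i^\dagger.$$

Multiply the form on $H(D^S)$ by $\prod_{S\cap I}a_i\prod_{S\cap J}b_j^{-1}$; this does not affect 2.7(ii). For the new adjoints, $[\Lambda,d']=d^\dagger$ and $[\Lambda,d]=-d'^\dagger$. Commuting $\{d,d'\}=L$ with $\Lambda$, we get on $E^{n-1}$
$$\Box:=\{d,d^\dagger\}=1+\{d',d'^\dagger\}.$$
By 2.7(ii) we can take $\kappa=\Box^{-1}d^\dagger$. □

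**3.3.** *Choosing a pencil.* We prove the proposition in 3.1 by induction on $m$. We may assume $Z$ connected, and the case $m=0$ is clear.

The induction hypothesis implies that $H^l(Y)$ is orientable whenever $Y$ has even dimension $l<m$. Indeed, $H^l(Y\times\mathbb P^1)$ is the sum of $H^l_{\rm prim}(Y)$ and a hyperbolic motive, while $LH^{l-2}(Y)$ is isometric to $H^{l-2}$ of a hyperplane section.

Blowing up a point of $Z$ adds an orientable line to $V$. So we may assume that $V$ has even rank.

Replace $L$ by a sufficiently divisible multiple. For a smooth member $T$ of $|L|$ or $|2L|$, write $H^m(T)=V\oplus\mathrm{Van}(T)$. This is an orthogonal sum of quadratic motives. The Euler characteristic of $T$ is even, so $\mathrm{Van}(T)$ has even rank.

As $T$ varies, the geometric monodromy of $\mathrm{Van}(T)$ is Zariski dense in the orthogonal group ([D, 4.4], [K]). By Chebotarev's theorem, for a Zariski dense set of $T$ the Frobenius $F$ on $\mathrm{Van}(T)(m/2)$ has no eigenvalue $\pm1$. Its characteristic polynomial is rational and independent of $\ell$. For these $T$, *the skew operator $F-F^{-1}$ orients $\mathrm{Van}(T)$.*

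Choose such divisors $T_1,T_2\in|L|$ and $T_\infty\in|2L|$ in general position, with equations $f_1$, $f_2$, $g$. Consider the pencil
$$T_t=\{f_1f_2=tg\}.$$
Each singular member other than $T_0=T_1\cup T_2$ has one ordinary double point, lying off the base locus. Put $D=T_1\cap T_2$ and $D'=D\cap T_\infty$.

**3.4.** *The limit at $t=0$.* We use two facts about Voevodsky motives with rational coefficients.

(a) A geometric motive over $k$ has a weight complex of Chow motives, whose ℓ-adic realization computes $\mathrm{gr}^W$ of its cohomology. Up to homotopy, this complex is functorial and compatible with cones and tensor products ([Bo], [Ao]).

(b) There is a monoidal nearby cycles functor $\Psi$, with specialization maps, compatible with the ℓ-adic realizations ([Ay1], [Ay2]).

Blow up $T_1\times0$ in $Z\times\mathbb P^1$. The pencil becomes semistable at $0$. Its two components are $T_2$ and the blowup $\tilde T_1$ of $T_1$ along $D'$, and they meet along $D$.

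The self-dual triangle for the nearby cycles of a two-component fiber [B2, 3.1 and 4.1] shows that the weight complex of $\Psi R\Gamma(T_t)$ realizes to
$$H^{q-2}(D)\xrightarrow{\ \gamma\ }H^q(\tilde T_1)\oplus H^q(T_2)\xrightarrow{\ \rho\ }H^q(D).\tag{3.4.1}$$

For $q\ne m-1$, the map $H^q(T_2)\to H^q(D)$ has a motivated right inverse, by the Lefschetz theorems. For $q=m-1$ it has a motivated left inverse, and its image $H^{m-1}(Z)$ is the whole image of $\rho$. The map $\gamma$ is the transpose of $\rho$. So (3.4.1) is the direct sum of its cohomology and a contractible complex, by motivated maps.

Thus $M:=\mathrm{gr}^W\Psi H^m(T_t)$ is a quadratic motive, and it splits orthogonally as $V\oplus M_{\rm van}$.

**Lemma.** *$M$ is orientable.*

*Proof.* The parts of weights $m\pm1$ together form a hyperbolic motive. The part of weight $m$ is $(\operatorname{Im}\gamma)^\perp/\operatorname{Im}\gamma$. Up to a hyperbolic summand, it is
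$$H^m(\tilde T_1)\oplus H^m(T_2)=V\oplus V\oplus\mathrm{Van}(T_1)\oplus\mathrm{Van}(T_2)\oplus H^{m-2}(D').$$
This is orientable by 3.1 and 3.3. □

The proposition now follows from the next lemma.

**3.5. Lemma.** *$M_{\rm van}$ is orientable.*

*Proof.* Let $r$ be the rank of $\mathrm{Van}(T_\infty)$. The local system $\det\mathrm{Van}(T_t)$ is a quadratic character, ramified exactly at the nodal members. Let $C\to\mathbb P^1$ be the double cover it defines, and let $U\subset C$ parametrize the smooth members. Choose points of $C$ over $0$ and $\infty$, and denote them by the same symbols.

Parallel transport along $U$ is an isometry $\det\mathrm{Van}(T_\infty)\to\det M_{\rm van}$. It suffices to show that it is motivated.

Let $f$ be the family over $U$ with fibers $(Z\smallsetminus T_t)^r$, and put $n=r(m+1)+1$. The sheaves $R^jf_!\mathbb Q_\ell$ vanish for $j<n-1$. Since $\mathrm{Van}(T_t)\subset H_c^{m+1}(Z\smallsetminus T_t)$, the determinant is a constant subsheaf of $R^{n-1}f_!\mathbb Q_\ell$. So every $\omega\in\det\mathrm{Van}(T_\infty)$ extends uniquely to a class
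$$\tilde\omega\in H^{n-1}(U,Rf_!\mathbb Q_\ell).$$

We construct a compactification to which 3.2 applies. In $Z\times C$, blow up the nodes, and blow up $T_1$ in the fibers over $0\in\mathbb P^1$. The result is strictly semistable over $C$, and the strict transform of the pencil has normal crossings with the fibers. Its $r$-th fiber power over $C$ is toroidal.

Take a projective toroidal resolution $\mathcal Y$ of this power that is an isomorphism over $U$ [KKMS]. Let $D_J$ be the reduced preimage of $C\smallsetminus U$. Let $D_I$ be the union of the $r$ horizontal boundary divisors and the fiber $\mathcal Y_\infty$.

The sum of the $r$ horizontal divisors is ample on $Z^r\times C$. The birational map $\mathcal Y\to Z^r\times C$ is an isomorphism off $D_J$. Hence some ample divisor on $\mathcal Y$ is a positive multiple of the horizontal boundary plus a divisor supported on $D_J$. Subtract large multiples of the fibers over $C\smallsetminus U$, and add the same number of copies of $\mathcal Y_\infty$. The class is unchanged, and it now has the form required in 3.2.

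Up to shift, the complex $E$ of 3.2 is the cone of the restriction $E_U\to E_\infty$. Here $E_U$ and $E_\infty$ are the weight complexes of $R\Gamma(U,Rf_!\mathbb Q)$ and $R\Gamma_c((Z\smallsetminus T_\infty)^r)$.

View $\omega$ as a cocycle of $E_\infty$ on the stratum $T_\infty^r$. It is cohomologous to the restriction of a cocycle $x\in E_U^{n-1}$ representing $\tilde\omega$. So, up to sign, $(0,\omega)=d(x,y)$ for some $y$. By 3.2, the first component of $\kappa(0,\omega)$ is a cocycle representing $\pm\tilde\omega$. This cocycle is a motivated function of $\omega$.

Finally, apply the specialization morphism at $0$,
$$R\Gamma(U,Rf_!\mathbb Q)\to\big(\Psi R\Gamma_c(Z\smallsetminus T_t)\big)^{\otimes r}.$$
By (a) and (b), it acts on weight complexes by algebraic correspondences. By 3.4, the weight complex of $\Psi R\Gamma_c(Z\smallsetminus T_t)$ is homotopy equivalent, by motivated maps, to the shifted cone of $H(Z)\to\mathrm{gr}^W\Psi H(T_t)$. So it has a motivated retraction onto $M_{\rm van}[-m-1]$.

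The composite of all these maps is a motivated map $\det\mathrm{Van}(T_\infty)\to M_{\rm van}^{\otimes r}$. Up to sign, it is parallel transport. □

## §4. Descent

**4.1. Proposition.** *$R=\mathbb Q$.*

Let $F=\mathbb Q(\theta)$, with $\theta^2\in\mathbb Q_{<0}$, be an imaginary quadratic field in which $p$ is inert. Let $T$ be its torus of elements of norm one. For $x\in R$, the element $x^2-\theta^2$ is invertible by (2.4.2). So we can form
$$\zeta(x):=\frac{x+\theta}{x-\theta}\in T(R).$$

**4.2. Lemma.** *$\zeta(x)\in T(\mathbb Q)\,T(R)^{2^j}$ for every $j$.*

*Proof.* Let $\mathcal T$ be the set of $\zeta\in T(R)$ for which the compact set $\{\varphi(\zeta):\varphi\in\Phi\}$ is not the whole circle. It contains $\zeta(x)$, which omits the value $1$. It is enough to write each $\zeta\in\mathcal T$ as a rational point times the square of an element of $\mathcal T$.

After multiplying by a rational point, we may assume that $\zeta$ omits $-1$. Then the norm of $1+\zeta$ is positive on $\Phi$. By (2.4.2) and the corollary in 3.1, it equals $qy^2$ with $q\in\mathbb Q_{>0}$ and $y\in R^\times$.

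Thus $q$ is a norm from $F$ locally at every place except possibly $p$. By Hilbert reciprocity and the Hasse norm theorem, $q=\alpha\bar\alpha$ for some $\alpha\in F$. Now $\zeta'=(1+\zeta)/(y\alpha)$ lies in $T(R)$, and $\zeta'^2=\zeta\,\bar\alpha/\alpha$. Since its square omits a point of the circle, so does $\zeta'$. □

**4.3.** *Proof of the proposition.* Let $\mathbb A$ be the ring of finite adeles prime to $p$. Let $T^0\subset T(\mathbb A)$ be the subgroup of elements that are units everywhere. By 2.2(iii), $T(R)\subset T(\mathbb A)$.

The group $T(\mathbb A)/T(\mathbb Q)T^0$ has some finite order $h$. Since $p$ is inert, $T(\mathbb Q)\cap T^0$ is the group of roots of unity of $F$; let $e$ be its order. Writing $\zeta^h=\zeta_0u$ with $\zeta_0\in T(\mathbb Q)$ and $u\in T^0$, we obtain a homomorphism
$$T(\mathbb A)/T(\mathbb Q)\to T^0,\qquad \zeta\mapsto u^e.$$

Take $\zeta=\zeta(x)$. By 4.2, $u^e$ is a $2^j$-th power in $T^0$ for every $j$. As $p\ne2$, it has a 2-adic component. That component lies in the odd-order torsion of $(\mathcal O_F\otimes\mathbb Z_2)^\times$, which is killed by 3. With $M=3he$ we conclude:
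$$\zeta(x)_2^M\in F^\times,\quad\text{and}\quad \zeta(x)_\ell^M/\zeta(x)_2^M\ \text{ is a unit for all }\ell\neq p.\tag{4.3.1}$$
In particular, $x_2$ is algebraic over $\mathbb Q$.

Suppose that $x_2=0$, and let $\ell\ne p$. Choose $F$ split at $\ell$, and embed it in $\mathbb Q_\ell$. Applying (4.3.1) to $x+s$ with $s\in\mathbb Q$ gives
$$\left|\frac{x_\ell+s+\theta}{x_\ell+s-\theta}\right|_\ell=\left|\frac{s+\theta}{s-\theta}\right|_\ell .$$
Letting $s$ tend to $-\theta$, we get $x_\ell=0$.

So $R$ embeds in $\mathbb Q_2$ with algebraic image, and is therefore an algebraic extension of $\mathbb Q$. This field embeds in $\mathbb Q_\ell$ for every $\ell\ne p$. By Chebotarev's theorem it equals $\mathbb Q$. □

## §5. Proofs of the theorems

**5.1.** *The Laplacian.* Let $\mathcal X$ be a projective strictly semistable model of relative dimension $n$, with geometric generic fiber $X$ and ample class $L$. Let $Y^{(a)}$ be the disjoint union of the $(a+1)$-fold intersections of components of its geometric special fiber.

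The first page of the weight spectral sequence ([RZ], [S]) is
$$E=\bigoplus_aH(Y^{(a)})\otimes S^a,$$
with $H^q(Y^{(a)})$ in degree $q+a$. Here $S^a$ is the irreducible $(a+1)$-dimensional representation of a second copy of $\mathfrak{sl}_2$, with lowering operator $N$ and raising operator $N^+$. In this section *weight* refers to this copy; it is the Frobenius weight minus the degree.

The differential $d$ is a signed sum of restriction and Gysin maps. It commutes with $L$ and $N$, raises the degree by one, and lowers the weight by one. Its cohomology is $\mathrm{gr}^WH^*(X)$.

Under $\mathfrak{sl}_2\times\mathfrak{sl}_2$, the operator $d$ therefore generates a quotient of $S^1\otimes S^1$. Put $d'=[N^+,d]$. By [GN, §§3–4], $[\Lambda,d']$ is, up to sign, the adjoint $d^\dagger$ for a positive rational combination of the forms of 2.1.

We have $\mathrm{Sym}^2(S^1\otimes S^1)=(S^2\otimes S^2)\oplus\mathbb Q$ and $d^2=0$. So the anticommutator on $S^1\otimes S^1$ is its invariant symmetric form times the single operator $\Box=\{d,d^\dagger\}$. This operator commutes with $d$ and with both copies of $\mathfrak{sl}_2$.

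By 4.1, the characteristic polynomial of $\Box$ is rational. So $E=E_0\oplus E_1$ as motives, where $\Box$ is nilpotent on $E_0$ and has a motivated inverse on $E_1$. The complex $E_1$ is contractible by a motivated homotopy.

On $E_0$ we have $\operatorname{tr}(d^\dagger d)=\frac12\operatorname{tr}\Box=0$. By 2.7 and the Cauchy–Schwarz inequality, $\operatorname{tr}(fd)=0$ for every motivated endomorphism $f$ of $E_0$. Hence
$$\text{every element of the ideal of motivated endomorphisms of }E_0\text{ generated by }d\text{ is nilpotent.}\tag{5.1.1}$$

**5.2. Lemma.** *If $\mathcal X$ is as in (∗), then $d=0$ on $E_0$.*

*Proof.* For a given $\ell$, the assertion says that the rank of $E_0$ is the sum of the Betti numbers of $X$. Neither number depends on $\ell$, so we work with the prime in (∗). We use induction on $n$, the case $n=0$ being trivial.

Let $E'_0$ be the corresponding complex of the hyperplane section. Its differential vanishes by induction. Restriction and Gysin maps give motivated chain maps $E_0\to E_0'\to E_0$, whose composite is $L+dh+hd$ with $h$ motivated.

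Now $L$ has a motivated left inverse on degrees $<n$, and a motivated right inverse on degrees $>n$. By (5.1.1), the first map is injective in degrees $<n$ and the second is surjective in degrees $>n$. So $d$ can be nonzero only on $E_0^{n-1}$ and $E_0^n$. These two differentials are transposes of each other, and it suffices to treat the first.

Let $C\subset E_0^{n-1}$ be its kernel, so that $C=\mathrm{gr}^WH^{n-1}(X)$. By weight-monodromy, $C$ is stable under $N^+$. Since $d'=\pm[L,d^\dagger]$ and $d$ vanishes in degrees $n-2$ and $n+1$, we have
$$dd'x=\pm L\Box x\qquad\text{for }x\in E_0^{n-1}.\tag{5.2.1}$$

Suppose that $C\neq E_0^{n-1}$. As $\Box$ is nilpotent, there is $x\notin C$ with $\Box x\in C$. By (5.2.1), $L\Box x$ is a coboundary, so $\Box x=0$ by hard Lefschetz on $X$.

Thus $\operatorname{Ker}\Box\not\subset C$. Both spaces are stable under the second $\mathfrak{sl}_2$. So we can find $x\in\operatorname{Ker}\Box$ of some weight $j\ge0$ with $N^+x=0$ and $N^jx\notin C$.

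By (5.2.1), $y=d'x$ is a cocycle. It has weight $j+1$, and
$$N^{j+1}y=\pm(j+1)\,dN^jx.$$
Weight-monodromy for $H^n(X)$ now gives $y=dx'$, with $x'$ of weight $j+2$. Hence
$$N^{j+1}x'\equiv\pm(j+1)N^jx\pmod C,$$
and so $N^{j+2}x'\in C$. But $N^{j+2}$ is injective on the part of weight $j+2$ of $E_0^{n-1}/C$. Therefore $x'\in C$, and then $N^jx\in C$, a contradiction. □

**5.3.** *Proof of Theorem A.* We may pull the cycles back to the alteration in (∗) and use its model $\mathcal X$.

Let $\iota$ be the map from $Y^{(0)}$ to $\mathcal X$, and put $Q=\iota^*\iota_*$. This is an algebraic correspondence on $Y^{(0)}$, equal to its own transpose. The special fiber is a principal divisor, so $Q$ is, up to sign, restriction to $Y^{(1)}$ followed by the Gysin map. Equivalently, $Q$ is a nonzero rational multiple of $dd'$ on the summand $H(Y^{(0)})$ of $E$.

By 5.2, $dd'$ vanishes on $E_0$. The vectors $d,d'$ span an isotropic plane in $S^1\otimes S^1$. Let $e,e'$ be the dual basis of a complementary isotropic plane. The Clifford relations give
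$$dd'\,(e'e)\,dd'=\Box^2dd'.$$
So a rational multiple of $\Box^{-2}e'e$ on $E_1$, extended by zero and projected to $H(Y^{(0)})$, is a motivated operator $\mathcal G$ with $Q\mathcal GQ=Q$.

Put $a=\iota^*\bar A$ and $b=\iota^*\bar B$. These are algebraic classes. Let $\ell$ be any prime for which $A$ and $B$ are homologically trivial. Weight-monodromy holds at $\ell$ by 5.2.

In (1.1.1) we may replace $\phi$ by its component of Frobenius weight zero. This component has the form $\iota_*\alpha$, and then $a=Q\alpha$. In the same way $b=Q\beta$. Therefore
$$\phi\cdot\bar B=\int\alpha\cdot Q\beta=\int\mathcal GQ\alpha\cdot Q\beta=\int\mathcal Ga\cdot b .$$
So $\langle A,B\rangle_\ell$ is the $\ell$-component of the single element $\bar A\cdot\bar B-\int\mathcal Ga\cdot b$ of $R$. By 4.1, this element is a rational number. □

**5.4.** *Proof of Theorem B.* Let $X_0$ be the geometric special fiber. The groups $H^a(X)$ with $a\ne n$ are pure, by weak Lefschetz and duality. If $n$ is even, the double points are rationally smooth and the vanishing cycles have weight $n$, so $H^n(X)$ is pure too. The case of curves is classical. So let $n=2m+1\ge3$.

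Let $\pi:Y\to X_0$ be the blowup of the double points $s\in\Sigma$, with exceptional quadrics $Z_s$. Let $\gamma_s\in H^{n+1}(Y)$ be the difference of the two rulings of $Z_s$, and $h_s$ their sum. Let $\mathcal R\subset\mathbb Q_\ell^\Sigma$ be the space of linear relations among the $\gamma_s$.

By Picard–Lefschetz theory ([Il]; compare [B2, 1.4–1.5]), $H^n(X)$ has weights $n-1$, $n$ and $n+1$, with $\mathrm{gr}^W_{n+1}=\mathcal R$ and $\mathrm{gr}^W_{n-1}=\mathcal R^*$. Up to a global sign, the map $N:\mathcal R\to\mathcal R^*$ is the restriction of the form $\sum e_sx_s^2$, where the positive integers $e_s$ are the thicknesses of the double points. This restriction is nondegenerate if $\mathcal R$ is defined over $\mathbb Q$, so it remains to prove that it is.

The annihilator in $H^{n-1}(Y)$ of all the $\gamma_s$ and $h_s$ is $H^{n-1}(X_0)=H^{n-1}(X)$. Let $L_0$ be ample on the model, and take the ample class $L=\pi^*L_0-\epsilon\sum Z_s$ on $Y$. On the annihilator, the form $\int Lxy$ is the Lefschetz form of $X$, so it is nondegenerate.

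Consequently the inverse form $\int x\cdot L^{-1}y$ is nondegenerate on the span of the $\gamma_s$ and $h_s$. The relations among these classes therefore form the kernel of their Gram matrix. Its entries lie in $R=\mathbb Q$. So $\mathcal R$ is defined over $\mathbb Q$. □
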